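\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\q}{\mathsf{q}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\La}{\langle}
\newcommand{\Ra}{\rangle}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}

\newcounter{thms}
\newcounter{other}
\numberwithin{other}{section}
\newtheorem{theorem}[thms]{Theorem}
\newtheorem{corollary}{Corollary}
\numberwithin{corollary}{thms}
\newtheorem{proposition}[other]{Proposition}
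\newtheorem{lemma}[other]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[other]{Remark}
\numberwithin{equation}{section}

\title[Multilinear commutators with arbitrary weights]{Two-weight inequalities for multilinear commutators with arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 42B20; Secondary: 42B25, 47B47}
\keywords{Multilinear commutators, two-weight inequalities, testing conditions, matrix measures, paraproducts}

\begin{document}
\begin{abstract}
We characterize the two-weight $L^2$ inequalities for commutators of smooth elliptic singular integrals, linear or multilinear and of any order, with no Muckenhoupt or doubling assumption on the weights. The conditions are an oscillation bound for the symbols and testing on finitely many functions per cube. They come from a $T1$ theorem for two matrix measures, which is proved by induction on the rank of a paraproduct.
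\end{abstract}
\maketitle

\section{Introduction and statement of main results}

This article is about the commutators $C^{\vec k,m}_{\{\vec b_j\}}(T)$ considered by Kunwar and Ou \cite{KO}. Here $T$ is an $m$-linear singular integral on $\R^n$, $m\geq1$, with kernel $K(x_0,\ldots,x_m)$, and it is commuted in its $j$-th entry with symbols $b_j^1,\ldots,b_j^{k_j}$. The resulting operator has kernel $K\Phi$, where
\begin{equation}\label{DefPhi}
\Phi(x_0,\ldots,x_m)=\prod_{j=1}^m\prod_{i=1}^{k_j}\big(b_j^i(x_0)-b_j^i(x_j)\big).
\end{equation}
The simplest example is $[b,T]f=bTf-T(bf)$.

We find necessary and sufficient conditions for such an operator to be bounded between $L^2$ spaces with arbitrary weights (Theorem \ref{main}). Sufficiency is a case of a $T1$ theorem in which $\Phi$ may be any function of finite rank (Theorem \ref{upper}), and necessity holds in similar generality (Theorem \ref{lower}). The same two theorems characterize the two-weight inequality for $T$ with matrix weights (Corollary \ref{matrixcor}). To our knowledge, Theorem \ref{main} is new already for the first order commutator of the Hilbert transform.

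The known characterizations of two-weight commutator bounds begin with a hypothesis on each weight. Coifman, Rochberg and Weiss \cite{CRW} treated Lebesgue measure. Bloom \cite{Bloom} showed that, for two $A_p$ weights, the commutator of the Hilbert transform is bounded exactly when $b$ lies in a weighted BMO space. This was extended to other Calder\'on--Zygmund operators by Holmes, Lacey and Wick \cite{HLW}, to iterated commutators in \cite{LORR,Hy21}, to unequal exponents in \cite{HLS}, and to matrix weights in \cite{IPT,LLSW}. The multilinear theory was started in \cite{KO}, where it is asked whether the assumptions on the weights can be weakened. Li \cite{Li} weakened them to multilinear $A_{\vec p}$ conditions together with an $A_\infty$ condition on the Bloom weight. For general weights there are sufficient conditions of bump type \cite{CM,MMW}. With two different symbols a gap remained even for Lebesgue measure: Hyt\"onen, Li and Oikari \cite{HLO} placed the norm of $[b_2,[b_1,T]]$ between two inequivalent joint oscillation conditions.

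For arbitrary measures one has to expect testing conditions in the sense of Sawyer \cite{Sawyer}. Indeed, if the two measures are mutually singular and $b$ is the indicator of a set separating them, then $[b,T]=\pm T$. For the Hilbert transform itself the characterization is due to Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{Lacey}, with common point masses treated by Hyt\"onen \cite{Hy18}. See \cite{SSU,ASU} for other kernels under energy or doubling hypotheses. A theorem of this kind does not settle the question for commutators, because $bT$ and $Tb$ are in general both unbounded. The cancellation between them is encoded by matrix weights, a point of view found in \cite{IPT}. For general matrix measures, a testing theorem was proved for well localized dyadic operators by Bickel, Culiuc, Treil and Wick \cite{BCTW}, following the scalar result of Nazarov, Treil and Volberg \cite{NTV}.

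We now introduce the conditions. Let $\sigma_0,\ldots,\sigma_m$ be locally finite Borel measures on $\R^n$, and let the symbols be complex Borel functions. For $1\leq j\leq m$, let $\cV_j$ be the span of the products $\prod_{i\in E}\overline{b_j^i}$, $E\subset\{1,\ldots,k_j\}$, the empty product being $1$. Define $\cV_0$ in the same way from the list of all the symbols. We assume that $\cV_j\subset L^2_{\rm loc}(\sigma_j)$, so that the truncated forms
\[
\Lambda_\epsilon(f_0,\ldots,f_m):=\int_{\delta>\epsilon}K\Phi\prod_{j=0}^m f_j(x_j)\,\dd\sigma_j(x_j)
\]
make sense for compactly supported $f_j\in L^2(\sigma_j)$. Here $\delta$ measures the distance to the diagonal. Let $\cN$ be the best constant in
\[
|\Lambda_\epsilon(f_0,\ldots,f_m)|\leq\cN\prod_{j=0}^m\|f_j\|_{L^2(\sigma_j)},\qquad\epsilon>0.
\]
When $\dd\sigma_0=w\,\dd x$ and $\dd\sigma_j=\mu_j^{-1}\dd x$, this is the uniform bound for the truncated commutators from $L^2(\mu_1)\times\cdots\times L^2(\mu_m)$ to $L^2(w)$. Let $\cT_j$ be the best constant in
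\begin{equation}\label{Test}
|\Lambda_\epsilon(\chi_Qf_0,\ldots,\chi_Qf_m)|\leq\cT_j\prod_{i=0}^m\|\chi_Qf_i\|_{L^2(\sigma_i)},
\end{equation}
where $Q$ is any cube, $\epsilon>0$, $f_j$ is arbitrary, and $f_i\in\cV_i$ for all $i\neq j$.

\begin{theorem}\label{main}
Let $K$ be a smooth elliptic $m$-linear kernel of order $mn$, and let $\Phi$ be given by \eqref{DefPhi} with at least one symbol. Then
\[
\cN\approx\sup_Q\frac1{|Q|^m}\left(\int_{Q^{m+1}}|\Phi|^2\,\dd\sigma_0\cdots\dd\sigma_m\right)^{1/2}+\max_{0\leq j\leq m}\cT_j.
\]
The constants depend only on $n$, $m$, $\vec k$ and the kernel bounds. The upper bound for $\cN$ does not require ellipticity.
\end{theorem}

The kernels are defined in Subsection \ref{SubSecDef}. They include those of the Hilbert and Beurling transforms and of the vectors of linear or multilinear Riesz transforms. With Lebesgue measure, the theorem gives a necessary and sufficient joint condition, of testing type, for the commutators of \cite{HLO}. It is enough to check \eqref{Test} on orthogonal bases of the spaces $\chi_Q\cV_i$, so the first order linear case reads as follows.

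\begin{corollary}\label{firstorder}
Let $T$ have a smooth elliptic linear kernel of order $n$, let $\sigma,w$ be locally finite measures, and let $b\in L^2_{\rm loc}(\sigma+w)$. The truncations of $f\mapsto[b,T](f\sigma)$ are uniformly bounded from $L^2(\sigma)$ to $L^2(w)$ if and only if the following hold, uniformly over cubes and truncations.
\begin{enumerate}
\item $\int_Q\int_Q|b(x)-b(y)|^2\,\dd w(x)\,\dd\sigma(y)\lesssim|Q|^2$.
\item $\|\chi_Q[b,T](f\sigma)\|_{L^2(w)}\lesssim\|f\|_{L^2(\sigma)}$ for $f=\chi_Q$ and for $f=\overline{(b-\La b\Ra_Q^\sigma)}\chi_Q$, where $\La b\Ra^\sigma_Q$ is the $\sigma$-average of $b$ on $Q$.
\item Condition {\rm(2)} holds for the transpose of $T$, with $\sigma$ and $w$ interchanged.
\end{enumerate}
\end{corollary}

The product structure of \eqref{DefPhi} plays no part in the upper bound, and only two of the exponents have to equal $2$. By \emph{finite rank data} we mean the following: locally finite measures $\sigma_j$; exponents $1<p_j\leq\infty$ such that $E_2:=\{j:p_j=2\}$ has at least two elements; spaces $\cV_j\subset L^{p_j'}_{\rm loc}(\sigma_j)$ of dimension at most $d$; and a function $\Phi$ with $\overline\Phi\in\cV_0\otimes\cdots\otimes\cV_m$. Define $\cN$, and $\cT_j$ for $j\in E_2$, as above with the norms of $L^{p_i}(\sigma_i)$. In \eqref{Test} we now require $f_i\in\cV_i$ for $i\in E_2\setminus\{j\}$ only. Put
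\[
\cA:=\sup_Q\ \sup_{\|f_j\|_{L^{p_j}(\sigma_j)}\leq1}\ \ell(Q)^{-\lambda}\int_{Q^{m+1}}|\Phi|\prod_{j=0}^m|f_j(x_j)|\,\dd\sigma_j(x_j).
\]

\begin{theorem}\label{upper}
Let $K$ be a smooth $m$-linear kernel of order $\lambda>0$. For all finite rank data,
\[
\cN\lesssim\cA+\max_{j\in E_2}\cT_j,
\]
with a constant depending only on $n$, $m$, $d$, $\lambda$ and the kernel bounds.
\end{theorem}

Clearly $\cT_j\leq\cN$. The remaining lower bound is elementary.

\begin{theorem}\label{lower}
In Theorem \ref{upper}, suppose also that $K$ is elliptic and that $\Phi$ vanishes almost everywhere on the diagonal with respect to $\sigma_0\times\cdots\times\sigma_m$. Then $\cA\lesssim\cN$.
\end{theorem}

For instance, these two theorems reduce the boundedness of a bilinear commutator from $L^2\times L^2$ to $L^1$, with arbitrary weights, to $\cA<\infty$ and testing in one input at a time. They also give the following.

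\begin{corollary}\label{matrixcor}
Let $K$ be a smooth elliptic linear kernel of order $\lambda$, and let $V,W$ be $d\times d$ matrix measures without common point masses. The operators
\[
T_\epsilon f(x)=\int_{\delta(x,y)>\epsilon}K(x,y)\,\dd V(y)f(y)
\]
are uniformly bounded from $L^2(V)$ to $L^2(W)$ if and only if, uniformly in $Q$, $\epsilon$ and $c\in\C^d$, one has $\|W(Q)^{1/2}V(Q)^{1/2}\|\lesssim\ell(Q)^\lambda$ and
\[
\|\chi_QT_\epsilon(c\chi_Q)\|_{L^2(W)}\lesssim\|c\chi_Q\|_{L^2(V)},\qquad
\|\chi_QT_\epsilon^*(c\chi_Q)\|_{L^2(V)}\lesssim\|c\chi_Q\|_{L^2(W)}.
\]
\end{corollary}

The proof uses martingale decompositions, paraproducts, and the matrix Carleson embedding theorem of Culiuc and Treil \cite{CT}, as does \cite{BCTW}. The use of higher smoothness of the kernel through polynomial approximation is familiar from the weighted Alpert wavelets of Rahm, Sawyer and Wick \cite{RSW}. Two further ingredients are needed. First, a matrix measure may be doubling in some directions of $\C^d$ and not in others, so cubes cannot be sorted into doubling and non-doubling ones. We use instead delayed averages, defined by a linear recursion like that of a Kalman filter. They reduce the paraproduct to one whose increments lie in a fixed finite dimensional space. Second, we bound such paraproducts by induction on the dimension of that space.

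\begin{remark}
We do not treat the full range of exponents in \cite{KO}. Some restriction is needed for conditions of this form, since testing on cubes does not characterize two-weight $L^p$ bounds for Riesz transforms when $p\neq2$ \cite{ALSU}.
\end{remark}

Section \ref{SecRank} contains the induction on the rank, and Section \ref{SecMatrix} applies it to matrix measures. The results stated above are deduced in Section \ref{SecComm}. Appendix \ref{SecApp} proves the embedding theorem in the form that we use.

\subsection{Definitions of kernels and matrix measures}\label{SubSecDef}
Cubes are half-open with sides parallel to the axes. On $\R^n$ we let $|x|$ denote the $\ell^1$ norm. Put $\delta(x_0,\ldots,x_m)=(n\sum_{i<j}\|x_i-x_j\|_2^2)^{1/2}$, so that $|x_i-x_j|\leq\delta$. Let $N$ be the least integer greater than $\max(\lambda,1+n/2)$; thus $N=mn+1$ when $\lambda=mn$. A \emph{smooth kernel of order $\lambda$} is a function $K$ of class $C^N$ on $\{\delta>0\}$ with
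\[
|\partial^\alpha K|\leq C\delta^{-\lambda-|\alpha|},\qquad|\alpha|\leq N.
\]
It is \emph{elliptic} if $|K|\gtrsim\delta^{-\lambda}$. We allow $K$ to have finitely many components, in which case the norm and testing inequalities are understood for each component. We fix $\kappa$ with $\max(2\lambda,n+2)<\kappa<2N$ and set $\omega(x)=(1+|x|)^{-\kappa}$.

For a positive semidefinite matrix $A$, write $|c|_A^2=\La Ac,c\Ra$. A \emph{matrix measure} $V$ is a locally finite Borel measure with positive semidefinite $d\times d$ values, and $\|f\|^2_{L^2(V)}=\int\La\dd V f,f\Ra$. In finite rank data we allow each variable $x_j$ to carry a label from a finite set. The measures and functions may depend on the labels, while $K$, $\delta$ and cubes ignore them. This is used only for Corollary \ref{matrixcor}.

\section{Paraproducts of finite rank}\label{SecRank}

Consider a rooted tree in which each node has a nonempty, at most countable set of children. We write $\hat J$ for the parent of $J$ and $J\leq I$ when $J$ is $I$ or a descendant of $I$. Let $\ch_s(I)$ be the set of descendants of $I$ of generation $s$, and $\ch(I)=\ch_1(I)$. For a family of vectors $(F_I)$ put $\dot F_I=F_I-F_{\hat I}$, with $\dot F_I=F_I$ at the root.

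Suppose that positive definite $d\times d$ matrices $V_I=\sum_{J\in\ch(I)}V_J$ are given. We call $F$ a \emph{martingale} if
\[
\|F\|^2:=\sum_I|\dot F_I|_{V_I}^2<\infty\qquad\text{and}\qquad\sum_{J\in\ch(I)}V_J\dot F_J=0\quad\text{for all }I.
\]
It is \emph{finite} if $\dot F$ vanishes beyond some generation. Let $\cH=\bigoplus_J\cH_J$ be an orthogonal sum of Hilbert spaces indexed by the nodes. For $g\in\cH$, let $g|_I$ be its projection to $\cH|_I:=\bigoplus_{J\leq I}\cH_J$.

\begin{proposition}\label{Rank}
Let $\cP$ be a vector space of dimension $r<\infty$, with linear maps $\iota_J:\cP\to\cH_J$ and positive definite Hermitian forms $\q_J$. Assume that for some $B\geq1$:
\begin{enumerate}
\item[(a)] $\|\iota_J\xi\|^2\leq\q_J(\xi)$ for all $J$ and $\xi$;
\item[(b)] $\sum_{J\in\ch_s(I)}\q_J\leq B2^{-s}\q_I$ for all $I$ and $s$;
\item[(c)] $\beta_J^-\q_{\hat J}\leq\q_J\leq\beta_J^+\q_{\hat J}$, where $\beta_J^\pm>0$ and $\sum_{J\in\ch(I)}(\beta_J^+)^2/\beta_J^-\leq B$ for all $I$.
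\end{enumerate}
Write $\iota\xi=(\iota_J\xi)_J\in\cH$. Let $h_I:\C^d\to\cH|_I$ and $\varphi_I:\C^d\to\cP$ be linear maps such that
\begin{enumerate}
\item[(d)] $\|h_Ic\|\leq|c|_{V_I}$, $\ \q_I(\varphi_Ic)\leq|c|_{V_I}^2$, and $(h_Ic-h_Jc)|_J=(\iota\varphi_Ic)|_J$ for $J\in\ch(I)$.
\end{enumerate}
Then $\Pi F:=\sum_Ih_I\dot F_I$ satisfies $\|\Pi F\|\leq C(d,r,B)\|F\|$ for every finite martingale $F$.
\end{proposition}

\begin{proof}
We induct on $r$. Fix $L$ and consider only martingales whose differences vanish beyond generation $L$. The norm $X$ of $\Pi$ on these is at most $L+1$. Let $X'$ be the best constant in
\begin{equation}\label{DualTest}
|\La\Pi F,\iota\rho\Ra|\leq X'\|F\|\,\|(\iota\rho)|_O\|,
\end{equation}
where $O$ is any node, $\rho\in\cP$, and $\dot F$ is supported on the proper descendants of $O$.

\emph{Step 1: $X\lesssim1+X'$.} Let $P_I$ be the orthogonal projection onto $(\iota\cP)|_I$. Let $D_I$ be the orthogonal projection onto
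\[
\Big(\cH_I\oplus\bigoplus_{J\in\ch(I)}(\iota\cP)|_J\Big)\ominus(\iota\cP)|_I.
\]
The $D_I$ are mutually orthogonal, and $\sum_{J\leq I}D_J=1-P_I$ on $\cH|_I$ by telescoping. By (d), $D_Jh_I=D_Jh_J$ for $J\leq I$. Consequently,
\[
\sum_I(1-P_I)h_I\dot F_I=\sum_JD_Jh_JF_J,\qquad\sum_{J\leq I}\|D_Jh_Jc\|^2\leq|c|_{V_I}^2.
\]
By Lemma \ref{Carleson} and Remark \ref{CarlesonRem}, this part of $\Pi F$ has norm $\lesssim\|F\|$. If $r=0$, the proof is finished.

It remains to estimate $\sum_I\La h_I\dot F_I,P_Ig\Ra$ for $g\in\cH$. The term at the root is at most $\|F\|\|g\|$. For $I$ of generation less than $L$, consider the contraction
\[
H_I:(c_J)_{J\in\ch(I)}\mapsto\sum_{J\in\ch(I)}h_Jc_J
\]
on the Hilbert space of families with $\sum_JV_Jc_J=0$, normed by $(\sum_J|c_J|^2_{V_J})^{1/2}$. For $J\in\ch(I)$ we have $P_Jg=(P_Ig+D_Ig)|_J$. Hence the other terms contribute at most
\[
\|F\|\Big(\|g\|+\Big(\sum_I\|H_I^*P_Ig\|^2\Big)^{1/2}\Big).
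\]
By duality, \eqref{DualTest} says that $\sum_{I\leq O}\|H_I^*\iota\rho\|^2\leq X'^2\|(\iota\rho)|_O\|^2$. Apply Lemma \ref{Carleson} to the subspace $\iota\cP\subset\cH$ and the seminorms $\|g|_I\|$. It gives $\sum_I\|H_I^*P_Ig\|^2\lesssim X'^2\|g\|^2$, as required.

\emph{Step 2: removing the direction $\rho$.} Fix $O$ and $\rho\neq0$ in \eqref{DualTest}. From now on all nodes are in the subtree with root $O$. Split $\iota_J=\iota_J'+\iota_J''$, where
\[
\iota_J''\xi=\frac{\q_J(\xi,\rho)}{\q_J(\rho)}\,\iota_J\rho.
\]
The maps $\iota_J'$ are defined on $\cP/\C\rho$. With the quotient forms $\min_{t\in\C}\q_J(\xi-t\rho)$, they satisfy (a)--(c) with the same $B$. To estimate $\iota''$, put
\[
\varepsilon_I^2=\|(\iota\rho)|_I\|^2/\q_I(\rho)\leq2B.
\]
By Cauchy--Schwarz and (a),
\[
\|\iota_J''\xi\|^2\leq\q_J(\xi)\min\big(1,\|\iota_J\rho\|\,\q_J(\rho)^{-1/2}\big).
\]
Sum over $J\in\ch_s(I)$. With the first entry of the minimum use (b). With the second, iterate (c) and use Cauchy--Schwarz. This gives
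\[
\sum_{J\in\ch_s(I)}\|\iota_J''\xi\|^2\leq\min\big(B2^{-s},B^{s/2}\varepsilon_I\big)\,\q_I(\xi).
\]
Taking a geometric mean and summing in $s$, we find $\theta=\theta(B)>0$ such that
\begin{equation}\label{Small}
\|(\iota''\xi)|_I\|^2\lesssim\varepsilon_I^{2\theta}\q_I(\xi).
\end{equation}

We also have the packing estimate
\begin{equation}\label{Pack}
\sum_{I\leq O}\varepsilon_I^\theta\|(\iota\rho)|_I\|^2\lesssim\|(\iota\rho)|_O\|^2.
\end{equation}
To see this, fix $I$ with $\varepsilon_I>0$ and put $t_s=\sum_{J\in\ch_s(I)}\|\iota_J\rho\|^2\leq B2^{-s}\q_I(\rho)$. Let $s_0\geq0$ be the least integer with $2^{-s_0}\leq\varepsilon_I^2/(2B)$. The terms with $s>s_0$ make up at most half of $\sum_st_s$, and $\varepsilon_I^2\leq4B2^{-s_0}$. Thus $\varepsilon_I^\theta\sum_st_s\lesssim\sum_s2^{-\theta s/2}t_s$. Summing in $I$ proves \eqref{Pack}.

\emph{Step 3: stopping and absorption.} For $\Gamma\geq1$, let $\cG$ be the set of nodes $J$ with $\sum_{J\leq I\leq O}\varepsilon_I^\theta\leq\Gamma$. It contains the ancestors of each of its nodes. We write $\chi_\cG$ for the corresponding coordinate projection. By \eqref{Pack} and Chebyshev's inequality,
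\begin{equation}\label{Outside}
\sum_{J\notin\cG}\|\iota_J\rho\|^2\lesssim\Gamma^{-1}\|(\iota\rho)|_O\|^2.
\end{equation}
Let $E_Ic=\chi_\cG(\iota''\varphi_Ic)|_I$, which is zero if $I\notin\cG$. The additivity of $V_J$ implies that $\sum_{J\leq I,\,J\in\cG}\varepsilon_J^\theta V_J\leq\Gamma V_I$. Let $F$ be any martingale on the subtree with root $I$. Cauchy--Schwarz in each coordinate, \eqref{Small} and Lemma \ref{Carleson} give
\begin{equation}\label{Err}
\Big\|\sum_{J\leq I}E_JF_J\Big\|^2\leq\Gamma\sum_{J\leq I}\varepsilon_J^{-\theta}\|E_JF_J\|^2\lesssim\Gamma\sum_{J\leq I,\,J\in\cG}\varepsilon_J^\theta|F_J|^2_{V_J}\lesssim\Gamma^2\|F\|^2.
\end{equation}
Nodes with $\varepsilon_J=0$ have $E_J=0$ and are omitted here.

Set $h_I''=\sum_{J\leq I}E_J$ and $h_I'=\chi_\cG h_I-h_I''$. By \eqref{Err} for constant martingales, $\|h_I'c\|\lesssim\Gamma|c|_{V_I}$. Moreover,
\[
(h_I'c-h_J'c)|_J=\chi_\cG(\iota'\varphi_Ic)|_J,\qquad J\in\ch(I).
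\]
The induction hypothesis therefore gives $\|\sum_Ih_I'\dot F_I\|\lesssim\Gamma\|F\|$. By \eqref{Err}, the same bound holds for $\sum_Ih_I''\dot F_I=\sum_JE_JF_J$. Hence $\|\chi_\cG\Pi F\|\lesssim\Gamma\|F\|$. Together with \eqref{Outside}, this yields $X'\lesssim\Gamma+\Gamma^{-1/2}X$. Choose $\Gamma$ large in terms of $d,r,B$. Since $X<\infty$, Step 1 gives $X\leq C(d,r,B)$, independently of $L$.
\end{proof}

\section{A $T1$ estimate for matrix measures}\label{SecMatrix}

In this section $V$ and $W$ are compactly supported matrix measures. Put
\[
\tV_k(x)=\int\omega(2^k(y-x))\,\dd V(y),
\]
and define $\tW_k(x)$ likewise. Let $\sK_0,\ldots,\sK_L$ be matrix functions of class $C^N$ on $\R^n\times\R^n$, with $\sK_k$ supported in $\{|x-y|\leq2^{-k}\}$. Write
\[
T_kf(x)=\int\sK_k(x,y)\,\dd V(y)f(y),\qquad T^k=\sum_{j\geq k}T_j,
\]
where $T_k=0$ for $k>L$. Vectors are identified with constant functions.

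\begin{proposition}\label{Matrix}
Assume that
\begin{equation}\label{HypK}
\big\|\tW_k(x)^{1/2}\,\partial^\alpha\sK_k(x,y)\,\tV_k(x)^{1/2}\big\|\leq2^{k|\alpha|},\qquad|\alpha|\leq N.
\end{equation}
Assume also that for every $k$, every cube $P$ of side $2^{-k}$ and every $c\in\C^d$,
\begin{equation}\label{HypT}
\|\chi_PT^kc\|_{L^2(W)}\leq|c|_{V(7P)},\qquad\|\chi_P(T^k)^*c\|_{L^2(V)}\leq|c|_{W(7P)}.
\end{equation}
Then $\|T^0\|_{L^2(V)\to L^2(W)}\leq C(n,d,N,\kappa)$.
\end{proposition}

By passing to the ranges of $V(\R^n)$ and $W(\R^n)$, we may assume that these matrices are invertible. Their sizes may then differ, which does not affect the argument. For $i\leq j$, the definition of $\omega$ and $\kappa>n$ give
\begin{equation}\label{Tails}
\begin{gathered}
\tV_j(x)\leq(1+2^j|x-x'|)^\kappa\tV_j(x'),\qquad\tV_j(x)\leq\tV_i(x)\leq2^{\kappa(j-i)}\tV_j(x),\\
\sum_{z\in2^{-j}\Z^n,\ |z-x|\leq C2^{-i}}\tV_j(z)\lesssim\tV_i(x),
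\end{gathered}
\end{equation}
and the same holds for $W$. In particular, the hypotheses are invariant, up to constants, under taking adjoints. We have $\int_{|y-x|\leq2^{-j}}\tr(\tV_j(x)^{-1}\dd V(y))\lesssim1$, so Cauchy--Schwarz and \eqref{HypK} yield
\begin{equation}\label{Point}
|\partial^\alpha T_jf(x)|^2_{\tW_j(x)}\lesssim4^{j|\alpha|}\int_{|y-x|\leq2^{-j}}\La\dd Vf,f\Ra,\qquad|\alpha|\leq N.
\end{equation}

\subsection{A tree of overlapping bumps}
We replace the indicators of dyadic cubes by positive functions with exponential tails. This avoids all boundary terms. Let $\psi_1$ be the piecewise linear function on $\R$ that interpolates the values $2^{-|z|}$, $z\in\Z$, and let $\psi(x)=\prod_i\psi_1(x_i)$. Then $\psi(x)\approx2^{-|x|}$ and $|\nabla\psi|\lesssim\psi$.

The function $\frac13(5\psi_1-2\psi_1(\cdot-1)-2\psi_1(\cdot+1))$ is the hat function $(1-|t|)_+$. Thus a bounded continuous function $u$ that is multiaffine on the cells of $2^{-j}\Z^n$ has the expansion
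\begin{equation}\label{Expand}
u(x)=\sum_{z\in2^{-j}\Z^n}u^\flat(z)\,\psi(2^j(x-z)).
\end{equation}
Here $u^\flat$ is obtained by applying $u\mapsto\frac13(5u-2u(\cdot-2^{-j})-2u(\cdot+2^{-j}))$ in each variable, and bounded coefficients in \eqref{Expand} are unique. For $j\geq1$, the second difference of $\psi_1$ with step $2^{-j}$ at $z\in2^{-j}\Z$ is $0$ if $z\notin\Z$. It is $2^{-j-1}\psi_1(z)$ at nonzero integers, and $-2^{-j}$ at $0$. Therefore $6^{-n}\psi\leq\psi^\flat\leq\psi$ on $2^{-j}\Z^n$.

We build a forest in which a node $I$ has a level $k=k(I)\geq0$, a center $x_I\in2^{-k}\Z^n$, and a function $\psi_I=a_I\psi(2^k(\cdot-x_I))$ with $a_I>0$. The roots are the terms of \eqref{Expand} for $u=1$ and $j=0$. The children of $I$ are the terms of \eqref{Expand} for $u=\psi_I$ and $j=k+1$. Distinct nodes may have the same level and center. The functions of each level sum to $1$, and $\psi_I=\sum_{J\in\ch(I)}\psi_J$. By uniqueness in \eqref{Expand},
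\begin{equation}\label{Trans}
6^{-n}\psi_I(z)\leq\sum_{J\in\ch_s(I),\ x_J=z}a_J\leq\psi_I(z),\qquad s\geq1,\quad z\in2^{-k-s}\Z^n.
\end{equation}
Since $\psi_I(z)\lesssim2^{2^k|x-z|}\psi_I(x)$, it follows that
\begin{equation}\label{Trans2}
\sum_{J\in\ch_s(I),\ x_J=z}\psi_J(x)\lesssim\psi_I(x)\,2^{-2^{k+s-1}|x-z|}.
\end{equation}

For $f\in L^2(V)$ and $g\in L^2(W)$, define
\[
V_I=\int\psi_I\,\dd V,\quad W_I=\int\psi_I\,\dd W,\quad F_I=V_I^{-1}\int\psi_I\,\dd Vf,\quad G_I=W_I^{-1}\int\psi_I\,\dd Wg.
\]
On each tree of the forest $F$ and $G$ are martingales. By orthogonality, $\sum_I|\dot F_I|_{V_I}^2\leq\|f\|^2$ and $\sum_I|\dot G_I|^2_{W_I}\leq\|g\|^2$. Let $\La\cdot,\cdot\Ra_I$ and $\|\cdot\|_I$ refer to $L^2(\psi_IW)$. Let $\cH_I=\bigoplus_{J\in\ch(I)}(\C^d,|\cdot|_{W_J})$, and put
\[
\Delta_Ig=(\dot G_J)_{J\in\ch(I)}\in\cH_I,\qquad\Delta g=(\Delta_Ig)_I\in\cH,\qquad[g]_I^2=\sum_{s\geq0}2^s\sum_{J\in\ch_s(I)}\|\Delta_Jg\|^2.
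\]
For locally Lipschitz $u$, \eqref{Trans2} shows that $\sum_{J\in\ch_s(I)}\|u-u(x_J)\|_J^2\to0$ as $s\to\infty$. This gives the Parseval identity $\La u,g-G_I\Ra_I=\La(\Delta u)|_I,\Delta g\Ra$. For any family of such functions $u_I$, Cauchy--Schwarz in each coordinate gives
\begin{equation}\label{Quasi}
\Big\|\sum_I(\Delta u_I)|_I\Big\|^2\leq2\sum_I[u_I]_I^2.
\end{equation}
The next two lemmas estimate the seminorms $[\cdot]_I$.

\begin{lemma}\label{Smooth}
Let $I$ have level $k\leq j$, and let $u$ be locally Lipschitz with
\[
|u(x)|^2_{\tW_j(x)}+4^{-j}|\nabla u(x)|^2_{\tW_j(x)}\leq U(x).
\]
\begin{enumerate}
\item If $U(x)=\mu(\{y:|y-x|\leq C2^{-j}\})$ for a measure $\mu$, then $\|u\|_I^2+2^{k-j}[u]_I^2\lesssim\int\psi_I\,\dd\mu$.
\item If $j=k$ and $U(x)=(1+2^k|x-x_I|)^C$, then $[u]_I^2\lesssim a_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), replace $U$ by $\int2^{-2^{j+1}|x-y|}\dd\mu(y)$, which majorizes it up to a constant. In both cases $U(x')\lesssim2^{2^{j+1}|x-x'|}U(x)$, and $\Sigma:=2^{jn}\int\psi_IU\,\dd x$ is bounded by a multiple of the asserted right hand side.

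The measure $\dd\nu(x)=\tr(\tW_j(x)^{-1}\dd W(x))$ gives bounded mass to each cube of side $2^{-j}$. Hence $\int\psi_IU\,\dd\nu\lesssim\Sigma$. Since $\dd W(x)\leq\tW_j(x)\,\dd\nu(x)$, we get $\|u\|_I^2\lesssim\Sigma$. Integration along a segment and \eqref{Tails} give
\[
|u(x)-u(z)|^2_{\tW_j(x)}\lesssim t^2(1+t)^\kappa4^tU(x),\qquad t=2^j|x-z|.
\]
If $k+s\geq j+3$, the decay in \eqref{Trans2} dominates $4^t$. Summing over $z\in2^{-k-s}\Z^n$, we obtain
\[
\sum_{J\in\ch_s(I)}\|\Delta_Ju\|^2\leq\sum_{J\in\ch_s(I)}\|u-u(x_J)\|_J^2\lesssim4^{j-k-s}\int\psi_IU\,\dd\nu\lesssim4^{j-k-s}\Sigma.
\]
For smaller $s$ the left side is at most $\|u\|_I^2$. Multiply by $2^s$ and sum.
\end{proof}

Define
\[
M_I=V_I+\tau a_I\tV_{k(I)}(x_I)\approx a_I\tV_{k(I)}(x_I),
\]
where $\tau=\tau(n,\kappa)>0$ is chosen so that
\begin{equation}\label{Super}
\sum_{J\in\ch(I)}(M_J-V_J)\leq\tfrac14M_I.
\end{equation}
To see that this is possible, normalize $k(I)=0$, $x_I=0$ and $a_I=1$. Integrating $\psi_I=\sum_J\psi_J$ gives $\sum_Ja_J=2^n$. The function $\Omega(y)=\sum_Ja_J\omega(2(y-x_J))$ then satisfies $\Omega/\omega\to2^{n-\kappa}<\frac14$ at infinity, by dominated convergence. As $\psi>0$, we have $\tau\Omega\leq\frac14(\psi+\tau\omega)$ for small $\tau$, which gives \eqref{Super}.

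From now on we abbreviate $T_I=T_{k(I)}$ and $T^I=T^{k(I)}$.

\begin{lemma}\label{Moments}
For every $f\in L^2(V)$,
\[
[T_If]_I^2\lesssim\sum_{s\geq1}2^{-s}\sum_{J\in\ch_s(I)}\Big|\int\psi_J\,\dd Vf\Big|^2_{M_J^{-1}}.
\]
\end{lemma}

\begin{proof}
Let $k=k(I)$, and fix $x$ and $|\alpha|\leq1$. The matrix function
\[
\zeta(y)=2^{-k|\alpha|}\tW_k(x)^{1/2}\partial_x^\alpha\sK_k(x,y)\tV_k(x)^{1/2}
\]
is bounded by $1$, has Lipschitz constant $\lesssim2^k$, and is supported in $\{|y-x|\leq2^{-k}\}$. Let $\zeta_j$ be its multiaffine interpolant on $2^{-j}\Z^n$. Apply \eqref{Expand} to each term of the uniformly convergent series $\zeta=\zeta_{k+1}+\sum_{j>k+1}(\zeta_j-\zeta_{j-1})$. This writes $\zeta$ as a combination of the functions $\psi(2^j(\cdot-z))$, with $j>k$, $z\in2^{-j}\Z^n$, $|z-x|\leq C2^{-k}$, and coefficients of norm $\lesssim2^{k-j}$.

Put $f_{j,z}=\int\psi(2^j(y-z))\,\dd V(y)f(y)$. With sums over the same $j$ and $z$,
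\[
4^{-k|\alpha|}|\partial^\alpha T_kf(x)|^2_{\tW_k(x)}\lesssim\Big(\sum_{j,z}2^{k-j}|f_{j,z}|_{\tV_k(x)^{-1}}\Big)^2\lesssim\sum_{j,z}2^{k-j}|f_{j,z}|^2_{\tV_j(z)^{-1}}.
\]
The last step uses Cauchy--Schwarz, the inequality $|c|^2_{A^{-1}}\leq\tr(A^{-1}A')|c|^2_{A'^{-1}}$, and the bound $\sum_z\tr(\tV_k(x)^{-1}\tV_j(z))\lesssim1$ from \eqref{Tails}. Lemma \ref{Smooth}(1), with a discrete measure $\mu$, now gives
\[
[T_kf]_I^2\lesssim\sum_{j>k}2^{k-j}\sum_{z\in2^{-j}\Z^n}\psi_I(z)|f_{j,z}|^2_{\tV_j(z)^{-1}}.
\]
The lower bound in \eqref{Trans} finishes the proof.
\end{proof}

We will combine Lemma \ref{Moments} with $|V_Jc|_{M_J^{-1}}\leq|c|_{V_J}$ and with the inequality
\begin{equation}\label{Chain}
\sum_I\sum_{s\geq1}2^{-s}\sum_{J\in\ch_s(I)}|Z_J-Z_I|^2_{V_J}\lesssim\sum_J|\dot Z_J|^2_{V_J}.
\end{equation}
This holds for any family $Z$ on any subtree. To prove it, write $Z_J-Z_I$ as a sum of $s$ differences, and use Cauchy--Schwarz and the additivity of $V_J$.

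\subsection{Reduction to a paraproduct}
Start from $\La T^0f,g\Ra=\sum_I\La T_If,g\Ra_I$. In the term with index $I$, split $f=(f-F_I)+F_I$ and $g=(g-G_I)+G_I$. Since $\sum_{J\leq I}\La T_J\cdot,\cdot\Ra_J=\La T^I\cdot,\cdot\Ra_I$, summation by parts gives
\begin{equation}\label{Decomp}
\begin{split}
\La T^0f,g\Ra={}&\sum_I\La T_I(f-F_I),g-G_I\Ra_I+\sum_I\La T^I\dot F_I,\dot G_I\Ra_I\\
&+\sum_I\La T^I\dot F_I,g-G_I\Ra_I+\sum_I\La T^I(f-F_I),\dot G_I\Ra_I.
\end{split}
\end{equation}
Only levels up to $L$ occur. By \eqref{Point} and Lemma \ref{Smooth}, $T_J$ is uniformly bounded from $L^2(\psi_JV)$ to $L^2(\psi_JW)$, so all the sums converge absolutely.

The first sum is $O(\|f\|\|g\|)$ by \eqref{Quasi}, Lemma \ref{Moments} and \eqref{Chain}, because
\[
\int\psi_J\,\dd V(f-F_I)=V_J(F_J-F_I).
\]
Next, $\psi_I$ is comparable to a constant on $7P$ when $P$ has side $2^{-k(I)}$. Summing \eqref{HypT} over a grid of such cubes gives
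\begin{equation}\label{NodeTest}
\|T^Ic\|_I\lesssim|c|_{V_I}.
\end{equation}
This bounds the second sum by $O(\|f\|\|g\|)$. The third sum is $\La\Pi_0F,\Delta g\Ra$, where
\[
\Pi_0F:=\sum_I(\Delta T^I\dot F_I)|_I.
\]

In the fourth sum, let $k=k(I)$. The term with index $I$ is the pairing in $L^2(\psi_IV)$ of $f-F_I$ with $(T^I)^*\dot G_I+\sum_{j\geq k}u_{I,j}$, where
\[
u_{I,j}(y)=\int\Big(\frac{\psi_I(x)}{\psi_I(y)}-1\Big)\sK_j(x,y)^*\,\dd W(x)\dot G_I.
\]
On the support of $\sK_j$, the factor in parentheses is $O(2^{k-j})$ and its gradient is $O(2^k)$. Interchange the roles of $V$ and $W$. The proof of \eqref{Point} shows that Lemma \ref{Smooth}(1) applies to $u_{I,j}$ with $\dd\mu=C4^{k-j}\La\dd W\dot G_I,\dot G_I\Ra$. Thus $[u_{I,j}]_I^2\lesssim2^{k-j}|\dot G_I|_{W_I}^2$, and by \eqref{Quasi} these functions contribute $O(\|f\|\|g\|)$. What remains is the third sum for the adjoint operator.

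By symmetry, Proposition \ref{Matrix} will follow from
\begin{equation}\label{Goal}
\|\Pi_0F\|\lesssim\|F\|.
\end{equation}
Different trees of the forest give orthogonal contributions, so we fix one tree. We may stop $F$ at level $L$, and so assume that it is finite.

\subsection{Delayed averages}
For a node $I$ of level $k$ and $c\in\C^d$, let $R_Ic$ be the function $\sum_{i<k}T_ic$ minus its Taylor polynomial of degree $N-1$ at $x_I$. For $i\leq k$ and $|\alpha|=N$, \eqref{Point} and \eqref{Tails} give
\[
|\partial^\alpha T_ic(x)|_{\tW_k(x)}\lesssim2^{kN}2^{-(N-\kappa/2)(k-i)}|c|_{\tV_k(x)}.
\]
This is summable in $i$ because $\kappa<2N$. By Taylor's formula, \eqref{Point} and \eqref{Tails}, for $|\alpha|\leq N$,
\begin{equation}\label{Taylor}
|\partial^\alpha R_Ic(x)|_{\tW_k(x)}+|\partial^\alpha T_Ic(x)|_{\tW_k(x)}\lesssim2^{k|\alpha|}(1+2^k|x-x_I|)^C|c|_{\tV_k(x_I)}.
\end{equation}
Lemma \ref{Smooth}(2) then implies
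\begin{equation}\label{RBound}
[R_Ic]_I+[T_Ic]_I\lesssim|c|_{M_I}.
\end{equation}

The differences $\dot F_I$ are square summable with respect to $V_I$, but need not be with respect to $M_I$. We therefore slow them down. For any family $F$, define $Y$ and $Z$ recursively, with $Y_{\hat I}=0$ at the root, by
\begin{equation}\label{Lag}
Y_I=Y_{\hat I}+M_I^{-1}V_I(F_I-Y_{\hat I}),\qquad Z_I=F_I-Y_I.
\end{equation}
Put
\[
\mathcal BF=\sum_I\big(\Delta(R_I\dot Y_I-T_IZ_I)\big)\big|_I.
\]
The $J$-th coordinate of $\mathcal BF$ is a finite sum. It depends linearly on the values of $F$ at $J$ and its ancestors.

\begin{lemma}\label{Delay}
Let $F$ be a martingale on the subtree with root $O$, extended by zero to the other nodes. Then $\|\mathcal BF\|^2\lesssim\sum_{I\leq O}|\dot F_I|^2_{V_I}$.
\end{lemma}

\begin{proof}
Both $Y$ and $Z$ vanish outside the subtree, and we work inside it. The operator $M_J^{-1}V_J$ is self-adjoint for the inner product given by $M_J$, with eigenvalues $t\in(0,1)$. Put $u_J=Z_{\hat J}+\dot F_J$. Then $\dot Y_J=M_J^{-1}V_Ju_J$ and $Z_J=u_J-\dot Y_J$. The inequalities $t(1-t)^2+t^2\leq t$ and $t(1-t)\leq t$ give
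\[
|Z_J|^2_{V_J}+|\dot Y_J|^2_{M_J}\leq|u_J|^2_{V_J},\qquad|V_JZ_J|_{M_J^{-1}}\leq|\dot Y_J|_{M_J}.
\]
By the martingale property,
\[
\sum_{J\in\ch(I)}|u_J|^2_{V_J}=|Z_I|^2_{V_I}+\sum_{J\in\ch(I)}|\dot F_J|^2_{V_J}.
\]
Summing level by level, we obtain $\sum_J|\dot Y_J|^2_{M_J}\leq\|F\|^2$. Hence $\sum_I[R_I\dot Y_I]_I^2\lesssim\|F\|^2$ by \eqref{RBound}, and $\sum_J|\dot Z_J|^2_{V_J}\leq4\|F\|^2$. For $J\leq I$ we also have
\[
|V_JZ_I|_{M_J^{-1}}\leq|\dot Y_J|_{M_J}+|Z_J-Z_I|_{V_J}.
\]
Lemma \ref{Moments} and \eqref{Chain} now give $\sum_I[T_IZ_I]_I^2\lesssim\|F\|^2$. The lemma follows from \eqref{Quasi}.
\end{proof}

Let $\mathbf 1_I$ be the indicator of $\{J:J\leq I\}$, and define
\[
h_Ic=(\Delta T^Ic)|_I+\mathcal B(c\mathbf 1_I)\in\cH|_I.
\]
By \eqref{NodeTest} and Lemma \ref{Delay}, $\|h_Ic\|\lesssim|c|_{V_I}$. Since $F=\sum_I\dot F_I\mathbf 1_I$,
\begin{equation}\label{Gauge}
\Pi_0F=\sum_Ih_I\dot F_I-\mathcal BF.
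\end{equation}
It remains to show that Proposition \ref{Rank} applies to the maps $h_I$.

\subsection{The increments have finite rank}
For $J\in\ch(I)$, put
\[
\Theta_J=1-M_J^{-1}V_J,\qquad\Xi_J=T_I+R_I-R_J.
\]
By the definition of $R_I$ and $R_J$, the function $\Xi_Jc$ is a polynomial of degree less than $N$. It is therefore the Taylor polynomial of $(T_I+R_I)c$ at $x_J$. Since $M_J\lesssim M_J-V_J\leq M_J$, the eigenvalues of $\Theta_J$ are bounded away from $0$, and $|\Theta_Jc|_{M_J}\leq|c|_{M_J-V_J}$. With \eqref{Super}, this gives
\begin{equation}\label{Theta}
|\Theta_Jc|_{M_J}\approx|c|_{M_J},\qquad\sum_{J\in\ch(I)}|\Theta_Jc|^2_{M_J}\leq\tfrac14|c|^2_{M_I}.
\end{equation}

Let $\mathrm{Pol}$ be the space of $\C^d$-valued polynomials of degree less than $N$, modulo constants. Let $\cP$ consist of the families $\xi=(p_J,v_J)_J$ in $\mathrm{Pol}\oplus\C^d$ such that, away from the root,
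\begin{equation}\label{System}
p_J=p_{\hat J}+\Xi_Jv_{\hat J},\qquad v_J=\Theta_Jv_{\hat J}.
\end{equation}
These transition maps are invertible. Thus $\xi$ is determined by its value at any one node, and that value is arbitrary. In particular, $\dim\cP$ is bounded in terms of $n,d,N$. For $J$ of level $k$, define
\begin{gather*}
\pi_J(p)=a_J\sum_{0<|\alpha|<N}4^{-k|\alpha|}|\partial^\alpha p(x_J)|^2_{\tW_k(x_J)},\\
\q_J(\xi)=C_0\big(\pi_J(p_J)+|v_J|^2_{M_J}\big),\qquad\iota_J\xi=\Delta_J\big(p_J+(T_J+R_J)v_J\big).
\end{gather*}
We check the hypotheses of Proposition \ref{Rank}.

\emph{Condition} (a). Lemma \ref{Smooth}(2), applied to $p-p(x_J)$, gives $\|\Delta_Jp\|^2\lesssim\pi_J(p)$. With \eqref{RBound}, this proves (a) for a large constant $C_0$.

\emph{Condition} (c). Let $J\in\ch(I)$. Put $t_J=1+2^{k(I)}|x_J-x_I|$ and $\gamma_J=a_J/a_I$. By \eqref{Trans}, $\gamma_J\lesssim2^{-t_J}$, so $\sum_{J\in\ch(I)}\gamma_Jt_J^C\lesssim1$ for any fixed $C$. Re-expansion of polynomials, \eqref{Tails} and \eqref{Taylor} give
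\begin{equation}\label{OneStep}
\begin{gathered}
\gamma_Jt_J^{-C}\pi_I\lesssim\pi_J\lesssim\gamma_Jt_J^C\pi_I,\qquad\gamma_Jt_J^{-C}M_I\lesssim M_J\lesssim\gamma_Jt_J^CM_I,\\
\pi_J(\Xi_Jc)\lesssim\gamma_Jt_J^C|c|^2_{M_I}.
\end{gathered}
\end{equation}
Apply these bounds and \eqref{Theta} to the map \eqref{System} and to its inverse. With a larger $C$, we obtain $\gamma_Jt_J^{-C}\q_I\lesssim\q_J\lesssim\gamma_Jt_J^C\q_I$. This proves (c).

\emph{Condition} (b). Let $k=k(I)$ and $s\geq1$. Only derivatives of positive order occur in $\pi_J$, so \eqref{Trans} gives
\[
\sum_{J\in\ch_s(I)}\pi_J(p)\lesssim4^{-s}\sum_{0<|\alpha|<N}4^{-k|\alpha|}|\partial^\alpha p(x_I)|_A^2,
\]
where
\[
A=\sum_{z\in2^{-k-s}\Z^n}\psi_I(z)(1+2^k|z-x_I|)^{2N}\tW_{k+s}(z).
\]
Group the points $z$ into cubes of side $2^{-k}$ and use \eqref{Tails}. This shows that $A\lesssim a_I\tW_k(x_I)$, and hence
\begin{equation}\label{PolDecay}
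\sum_{J\in\ch_s(I)}\pi_J(p)\lesssim4^{-s}\pi_I(p).
\end{equation}
Now let $\xi\in\cP$. By \eqref{Theta} and \eqref{OneStep}, for $i\geq1$,
\[
\sum_{S\in\ch_i(I)}\big(|v_S|^2_{M_S}+\pi_S(\Xi_Sv_{\hat S})\big)\lesssim4^{-i}|v_I|^2_{M_I}.
\]
For $J\in\ch_s(I)$, the polynomial $p_J=p_I+\sum_{J\leq S<I}\Xi_Sv_{\hat S}$ is a sum of $s+1$ terms. Cauchy--Schwarz and \eqref{PolDecay} give
\[
\sum_{J\in\ch_s(I)}\q_J(\xi)\lesssim(s+1)^24^{-s}\q_I(\xi),
\]
which implies (b).

\emph{Condition} (d). Let $\varphi_Ic=(p_S,v_S)_S$ be the element of $\cP$ whose value at $I$ is $(0,M_I^{-1}V_Ic)$. Then $\q_I(\varphi_Ic)\leq C_0|c|^2_{V_I}$. Let $F$ be the family equal to $c$ at $I$ and zero elsewhere. For this family, \eqref{Lag} gives $Y_S=v_S$ when $S\leq I$, and $Y_S=0$ otherwise.

Fix $I'\in\ch(I)$ and $J\leq I'$. On $J$ and its ancestors, $F$ agrees with $c\mathbf 1_I-c\mathbf 1_{I'}$. Therefore the $J$-th coordinate of $h_Ic-h_{I'}c$ is obtained by applying $\Delta_J$ to
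\begin{align*}
T_Ic+\sum_{J\leq S\leq I}(R_S\dot Y_S-T_SZ_S)&=\sum_{J\leq S\leq I}(R_S\dot Y_S+T_SY_S)\\
&=\sum_{J\leq S<I}\Xi_Sv_{\hat S}+(T_J+R_J)v_J.
\end{align*}
The last sum is $p_J$, so this coordinate is $\iota_J\varphi_Ic$. Thus (d) holds after dividing $h_I$ and $\varphi_I$ by a common constant.

Proposition \ref{Rank}, Lemma \ref{Delay} and \eqref{Gauge} now give \eqref{Goal}. This proves Proposition \ref{Matrix}.\qed

\section{Two-weight inequalities for multilinear commutators}\label{SecComm}

\subsection{Upper bound}
We prove Theorem \ref{upper} by applying Proposition \ref{Matrix} to two entries at a time. We may assume that $K$ is scalar. Cover $\{\delta\leq r\}$ by the sets $(3P)^{m+1}$, where $P$ runs over a grid of side $r$. Cauchy--Schwarz in two entries from $E_2$ gives
\begin{equation}\label{Single}
\int_{\delta\leq r}|\Phi|\prod_j|f_j|\,\dd\sigma_j\lesssim r^\lambda\cA\prod_j\|f_j\|_{L^{p_j}(\sigma_j)}.
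\end{equation}
For nonempty $E\subset E_2$, let $\cN_E$ be the best constant in \eqref{Test}, with the $L^{p_i}(\sigma_i)$ norms, when $f_i\in\cV_i$ is required just for $i\in E_2\setminus E$. Thus $\cN_{E_2}=\cN$ and $\cN_{\{j\}}=\cT_j$. The theorem follows by iterating the estimate
\begin{equation}\label{Iterate}
\cN_E\lesssim\cA+\cN_{E\setminus\{i\}}+\cN_{E\setminus\{j\}},\qquad i,j\in E,\quad i\neq j.
\end{equation}

To prove it, relabel so that $\{i,j\}=\{0,1\}$. Fix a cube $Q$ and admissible $f_2,\ldots,f_m$ with $\|\chi_Qf_l\|_{L^{p_l}(\sigma_l)}\leq1$. After a dilation, $\delta\leq\frac12$ on $Q^{m+1}$. Write $x'=(x_2,\ldots,x_m)$ and
\[
\Phi=\mathbf u(x_0)^*\,\Psi(x')\,\mathbf v(x_1).
\]
Here $\Psi$ is a matrix function, and the entries of the columns $\mathbf u$ and $\overline{\mathbf v}$ span $\cV_0$ and $\cV_1$, respectively. Put
\[
\dd W=\chi_Q\mathbf u\mathbf u^*\,\dd\sigma_0,\qquad\dd V=\chi_Q\mathbf v\mathbf v^*\,\dd\sigma_1.
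\]
The substitutions $f_0=\overline{\mathbf u^*g}$ and $f_1=\mathbf v^*f$ preserve the $L^2$ norms on $Q$, and send constant vectors to elements of $\cV_0$ and $\cV_1$. Every $f_0$ and $f_1$ arises in this way, apart from values on the sets where $\mathbf u$ or $\mathbf v$ vanishes. These values do not affect $\Lambda_\epsilon$.

Let $\eta$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Define
\[
K^{(k)}=K\big(\eta(2^k\delta)-\eta(2^{k+1}\delta)\big),\qquad\sK_k(x,y)=\int_{Q^{m-1}}K^{(k)}(x,y,x')\Psi(x')\prod_{l\geq2}f_l\,\dd\sigma_l.
\]
For $m=1$ there is no integration. Given $\epsilon\leq\frac12$, choose $L$ with $2^{-L-2}<\epsilon\leq2^{-L-1}$. Then $\La T^0f,g\Ra$ is the form on $Q^{m+1}$ with kernel $K\Phi\,(1-\eta(2^{L+1}\delta))$. By \eqref{Single}, it differs from $\Lambda_\epsilon$ by a form of norm $\lesssim\cA$. It therefore suffices to check \eqref{HypK} and \eqref{HypT} with a multiple of the right side of \eqref{Iterate} in place of $1$.

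Let $Q_s$, $s\geq0$, be the cube of side $2^{s+1-k}$ centered at $x$. In the integral defining $\partial^\alpha\sK_k(x,y)$, all $x_l$ lie in $Q_0$, and $|\partial^\alpha K^{(k)}|\lesssim2^{k(\lambda+|\alpha|)}$. Pair with constant vectors and apply the definition of $\cA$ on $Q_{\max(s,t)}$. This gives
\[
\big\|W(Q_t)^{1/2}\,\partial^\alpha\sK_k(x,y)\,V(Q_s)^{1/2}\big\|\lesssim2^{k|\alpha|}2^{\lambda\max(s,t)}\cA.
\]
We have $\tV_k(x)\lesssim\sum_s2^{-\kappa s}V(Q_s)$, and similarly for $W$. Since $\kappa>2\lambda$, summing the squared Hilbert--Schmidt norms proves \eqref{HypK} with constant $C\cA$.

Next, let $P$ have side $2^{-k}$, $k\leq L$, and meet $Q$. There is a cube $R$ with
\[
3P\cap Q\subset R\subset7P\cap Q.
\]
Indeed, take $R=Q$ if $\ell(Q)\leq3\ell(P)$, and otherwise slide $3P$ into $Q$. In $\La T^kc,\chi_Pg\Ra$ all the variables may be restricted to $R$, and the kernel is
\[
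K\Phi\,(1-\eta(2^{L+1}\delta))-K\Phi\,(1-\eta(2^k\delta)).
\]
The first term gives an average of the forms $\Lambda_{\epsilon'}$, and $f_1=\mathbf v^*c\in\cV_1$. It is therefore controlled by $\cN_{E\setminus\{1\}}$ on the cube $R$. The second term is $O(2^{k\lambda}|\Phi|)$, so it is controlled by $\cA$. Hence
\[
\|\chi_PT^kc\|_{L^2(W)}\lesssim\big(\cA+\cN_{E\setminus\{1\}}\big)|c|_{V(7P)}.
\]
The same argument for the adjoint gives the constant $\cA+\cN_{E\setminus\{0\}}$. This proves \eqref{Iterate} and Theorem \ref{upper}.\qed

\subsection{Lower bound}
We now prove Theorem \ref{lower}. The idea of freezing the kernel on distant cubes and absorbing the error is as in \cite{Hy21}.

For cubes $Q_0,\ldots,Q_m$, let $a<\infty$ be the norm of the form with kernel $\Phi$ on $\prod_jL^{p_j}(Q_j,\sigma_j)$. Expand $\Phi$ in Auerbach bases of the spaces $\chi_{Q_j}\overline{\cV_j}\subset L^{p_j'}(\sigma_j)$. These are bases of unit vectors whose coordinate functionals have norm one, so each coefficient has modulus at most $a$. Consequently,
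\begin{equation}\label{Auer}
\int_{Q_0\times\cdots\times Q_m}|\Phi|\prod_j|f_j|\,\dd\sigma_j\leq d^{m+1}a\prod_j\|\chi_{Q_j}f_j\|_{L^{p_j}(\sigma_j)}.
\end{equation}
When all $p_j=2$, the same expansion gives
\begin{equation}\label{HS}
a\leq\|\Phi\|_{L^2(Q_0\times\cdots\times Q_m)}\leq d^{m+1}a.
\end{equation}

Fix $r>0$ and a grid of side $\gamma r$, where $\gamma$ is a small constant. Suppose that a product of grid cubes contains a point $z$ with $r<\delta(z)\leq2r$. Choose a component of $K$, still denoted by $K$, with $|K(z)|\gtrsim r^{-\lambda}$. On the product we have $\delta>r/2$ and $|K-K(z)|\lesssim\gamma r^{-\lambda}$. By \eqref{Auer},
\[
r^{-\lambda}a\lesssim\cN+\gamma r^{-\lambda}a.
\]
For small $\gamma$ this gives $a\lesssim r^\lambda\cN$. Each grid cube occurs in boundedly many such products. Summing \eqref{Auer}, with Cauchy--Schwarz in two entries from $E_2$, we get
\[
\int_{r<\delta\leq2r}|\Phi|\prod_j|f_j|\,\dd\sigma_j\lesssim r^\lambda\cN\prod_j\|f_j\|_{L^{p_j}(\sigma_j)}.
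\]
Sum over dyadic $r\lesssim\ell(Q)$. The diagonal contributes nothing by assumption, so $\cA\lesssim\cN$.\qed

\subsection{Commutators and matrix weights}
The function \eqref{DefPhi} satisfies $\overline\Phi\in\cV_0\otimes\cdots\otimes\cV_m$, and it vanishes on the diagonal. By \eqref{HS}, $\cA$ is comparable to the supremum in Theorem \ref{main}. Thus Theorems \ref{upper} and \ref{lower} imply Theorem \ref{main} and Corollary \ref{firstorder}.

For Corollary \ref{matrixcor}, write $\dd W=\mathsf w\,\dd(\tr W)$ and $\dd V=\mathsf v\,\dd(\tr V)$. Let $\sigma_0$ and $\sigma_1$ be the products of $\tr W$ and $\tr V$ with counting measure on the labels $1,\ldots,d$. Take
\[
\Phi\big((x,i),(y,j)\big)=\big(\mathsf w(x)^{1/2}\mathsf v(y)^{1/2}\big)_{ij},\quad\cV_0=\{\overline{\mathsf w^{1/2}c}:c\in\C^d\},\quad\cV_1=\{\mathsf v^{1/2}c:c\in\C^d\}.
\]
Then $\Lambda_\epsilon(\overline{\mathsf w^{1/2}g},\mathsf v^{1/2}f)=\La T_\epsilon f,g\Ra_{L^2(W)}$, and $\Lambda_\epsilon$ vanishes when either argument is orthogonal to all functions of this form. Also $\|\Phi\|^2_{L^2(Q\times Q)}=\tr(W(Q)V(Q))$, and the diagonal is a null set. The corollary follows from \eqref{HS} and Theorems \ref{upper} and \ref{lower}.\qed

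\begin{remark}
The second test function in Corollary \ref{firstorder} cannot be omitted. Let $T$ be the Hilbert transform and $0<t<\frac12$. Take
\[
\dd w=x\chi_{(t,1)}\dd x,\qquad\dd\sigma=t^{-1}\chi_{(-t,0)}\dd y,\qquad b(y)=e^{iRy}\chi_{(-\infty,0)}(y).
\]
Only intervals $Q$ that meet both supports matter. Put $s=|Q\cap(t,1)|$, so that $s^2\leq2w(Q)\leq|Q|^2$. This gives (1). It also gives (3), since the transposed commutator of $\chi_Qw$ is $O(s)$ on $(-t,0)$. On $(t,1)$ we have $|[b,T](\chi_Q\sigma)(x)|\lesssim\min(\sigma(Q),(Rt)^{-1})/x$, also for truncations. So testing on $\chi_Q$ holds with an absolute constant when $R$ is large. However, $f=\overline b$ shows that $\cN\gtrsim(\log\frac1t)^{1/2}$.
\end{remark}

\begin{remark}
Let $m=1$ in Theorem \ref{lower}. Suppose that the principal value $Cf$ of the operator with kernel $K\Phi$ exists $\sigma_0$-almost everywhere for bounded $f$ with compact support. Then $\|C\|\approx\cN$. One direction is Fatou's lemma. For the other, the proof of Theorem \ref{lower} uses only separated supports, so $\cA\lesssim\|C\|$. By \eqref{Single}, the operator $C-e^{i\xi\cdot x}Ce^{-i\xi\cdot y}$ is then given by the absolutely convergent integral with kernel $(1-e^{i\xi\cdot(x-y)})K\Phi$. As in \cite{LT}, integrating in $\xi$ against the Fourier transform of $\eta(\delta/\epsilon)$ bounds the smooth truncations by a multiple of $\|C\|$. Finally, \eqref{Single} passes to the sharp truncations.
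\end{remark}

\appendix
\section{The Carleson embedding theorem}\label{SecApp}

The following is the theorem of Culiuc and Treil \cite{CT}, stated so as to cover both of its uses in Section \ref{SecRank}. The proof is their argument in variational form.

\begin{lemma}\label{Carleson}
Let $\mathcal X$ be a vector space with Hilbertian seminorms $\|\cdot\|_I$, indexed by a tree with root $O$, such that $\sum_{J\in\ch(I)}\|x\|_J^2\leq\|x\|_I^2$. Let $\mathcal Y\subset\mathcal X$ be a subspace of dimension at most $r$. Let $A_I$ be nonnegative Hermitian forms on $\mathcal Y$ with
\[
S_I(\xi):=\sum_{J\leq I}A_J(\xi)\leq\|\xi\|_I^2\qquad\text{for all $I$ and }\xi\in\mathcal Y.
\]
If $x\in\mathcal X$ and $\xi_I\in\mathcal Y$ minimizes $\|x-\xi\|_I$, then $\sum_IA_I(\xi_I)\leq C_r\|x\|_O^2$.
\end{lemma}

\begin{proof}
For $0\leq t\leq1$, let $e_I(t)$ be the minimum of $\|x-\xi\|_I^2+tS_I(\xi)$ over $\xi\in\mathcal Y$, attained at $\xi_I(t)$. Then
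\[
e_I(t)\geq tA_I(\xi_I(t))+\sum_{J\in\ch(I)}e_J(t),
\]
and so $\sum_ItA_I(\xi_I(t))\leq e_O(t)\leq\|x\|_O^2$.

Fix $I$ and pass to the quotient of $\mathcal Y$ by the null space of $\|\cdot\|_I$, on which $A_I$ and $S_I$ vanish. There $S_I$ is given by an operator $0\leq S\leq1$, and $\xi_I(t)=(1+tS)^{-1}\xi_I$. Hence $p(t)=\det(1+tS)\,\xi_I(t)$ is a polynomial of degree less than $r$, and $1\leq\det(1+tS)\leq2^r$. Diagonalize $A_I$ and use the equivalence of norms on scalar polynomials of degree less than $r$. We get
\[
A_I(\xi_I)=A_I(p(0))\lesssim_r\int_0^1tA_I(p(t))\,\dd t\leq4^r\int_0^1tA_I(\xi_I(t))\,\dd t.
\]
Summing in $I$ proves the lemma.
\end{proof}

\begin{remark}\label{CarlesonRem}
For the martingales of Section \ref{SecRank}, take $\|F\|_I^2=|F_I|^2_{V_I}+\sum_{J<I}|\dot F_J|^2_{V_J}$, and let $\mathcal Y$ be the constants. The minimizer at $I$ is $F_I$. Thus, if $\sum_{J\leq I}A_J(c)\leq|c|^2_{V_I}$ for all $I$ and $c$, then $\sum_IA_I(F_I)\leq C_d\|F\|^2$.
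\end{remark}

\end{document}
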